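\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[The slopes of $SU(2)$-abelian surgeries]{Instanton $L$-structures and the slopes of $SU(2)$-abelian surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kronheimer and Mrowka proved that the fundamental group of $r$-surgery on a nontrivial knot has an irreducible $SU(2)$ representation if $|r|\le 2$. We obtain the same conclusion for all slopes in an open dense subset of the real line that does not depend on the knot. In any bounded interval, the exceptional slopes $p/q$ lie within $O(1/q)$ of a finite set, and this order is optimal. We also show that $SU(2)$-abelian surgeries are instanton $L$-spaces, with no nondegeneracy hypothesis, for all slopes outside a closed discrete set. The proofs transfer Jabuka's count of \emph{$L$-structures} to instanton homology and refine it using the Chern--Simons filtration.
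\end{abstract}
\maketitle

\section{Introduction}

\subsection{Preface}
A $3$-manifold is \emph{$SU(2)$-abelian} if every homomorphism from its fundamental group to $SU(2)$ has abelian image. Kronheimer and Mrowka \cite{KM1} strengthened Property P by showing that $r$-surgery on a nontrivial knot in $S^3$ is never $SU(2)$-abelian when $|r|\le2$. For which other slopes is this true?

The published answers concern small slopes with special numerators. Work of Baldwin and Sivek \cite{BS2}, Baldwin, Li, Sivek and Ye \cite{BLSY}, and Farber, Reinoso and Wang \cite{FRW} gives all $|r|<5$ with prime power numerator. Li and Ye \cite{LY2} and Ghosh and Miller Eismeier \cite{GM} reach $|r|<6$ and $|r|\le 8$ under similar hypotheses, apart from surgeries on trefoils. These arguments have two limitations. They assume that the abelian representations are nondegenerate. They also end by identifying the knot, using a classification that is available only in genus at most two. In particular, they yield no slope with $|r|>8$, and no interval of slopes outside $[-2,2]$.

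In this article we show that the conclusion of Kronheimer and Mrowka holds for generic slopes of any size (Theorem \ref{main}).

Our starting point is an idea of Jabuka \cite{Jabuka}. Instead of asking whether a surgery is a Heegaard Floer $L$-space, he asks which of its spin$^c$-structures have minimal Floer group. He calls these $L$-structures, and shows that the genus and the slope alone force many of them to exist. We treat abelian representations in the same way. Some of them may be degenerate, but others are nondegenerate for every knot, and these turn out to be enough.

\subsection{Definitions}
Let $K\subset S^3$ be a knot with meridian $\mu$, longitude $\lambda$ and genus $g(K)$. Its Alexander polynomial $\Delta_K$ is taken to be symmetric with $\Delta_K(1)=1$. Slopes $r=p/q$ are in lowest terms, with $q>0$.

\begin{definition}
The set of \emph{$SU(2)$-abelian slopes} is
$$\cS=\{r\in\mathbb Q \mid S^3_r(K)\text{ is $SU(2)$-abelian for some nontrivial knot }K\}.$$
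\end{definition}

Mirroring shows that $\cS=-\cS$, and $\cS$ misses $[-2,2]$ by \cite{KM1}. We may therefore assume $r>2$ in all proofs. We write
$$\frac r2=\frac PQ\quad\text{in lowest terms.}$$
Thus $(P,Q)=(p,2q)$ for odd $p$, and $(P,Q)=(p/2,q)$ for even $p$. A diagonal $SU(2)$ representation of $\pi_1(S^3_r(K))$ acts on the off-diagonal part of $\mathfrak{su}(2)$ by one of the characters $\mu\mapsto e^{2\pi \mathrm ij/P}$, with $j\in\Z/P$.

\begin{definition}
An element $j\in\Z/P$ is an \emph{(instanton) $L$-structure} on $S^3_r(K)$ if $\Delta_K(e^{2\pi \mathrm ij/P})\ne0$. The number of $L$-structures is denoted by $\ell$.
\end{definition}

This is the usual nondegeneracy condition, imposed on one representation at a time. There are two sources of $L$-structures. First, $\Delta_K$ has at most $2g(K)$ roots, so $P-\ell\le2g(K)$. Second,
\begin{equation}\label{seed}
\text{every $j\in\Z/P$ of prime power order, including $0$, is an $L$-structure.}
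\end{equation}
Indeed, the corresponding cyclotomic polynomial does not take the value $\pm1$ at $1$, so it cannot divide $\Delta_K$.

A rational homology sphere $Y$ is an \emph{instanton $L$-space} if its framed instanton homology satisfies $\dim I^\#(Y;\C)=|H_1(Y;\Z)|$.

\subsection{Results}

\begin{theorem}\label{main}
For every $R>0$ there are a finite set $A_R\subset\R$ and a constant $C_R$ with the following property. If $|p/q|\le R$ and
$$\operatorname{dist}(p/q,A_R)>C_R/q,$$
then $\pi_1(S^3_{p/q}(K))$ has an irreducible $SU(2)$ representation for every nontrivial knot $K$.
\end{theorem}

The proof describes $A_R$ and $C_R$ explicitly. The next statement follows at once.

\begin{corollary}
A bounded interval contains only finitely many accumulation points of $\cS$, and a bounded number of elements of $\cS$ of each denominator. In particular, the closure of $\cS$ in $\R$ is countable and nowhere dense.
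\end{corollary}

For a \emph{fixed} knot, Lin \cite{Lin} bounded the distance between two $SU(2)$-abelian slopes, and Sivek and Zentner \cite{SZ} showed that these slopes are bounded and have at most one accumulation point. Theorem \ref{main} treats all knots at once. The uniformity comes from the following result.

\begin{theorem}\label{count}
Let $K$ be a nontrivial knot and let $r>0$. If $S^3_r(K)$ is $SU(2)$-abelian but is not an instanton $L$-space, then
\begin{equation}\label{ineq}
2g(K)\ \ge\ P-\ell\ >\ Q/2 .
\end{equation}
Moreover, $\Z/P$ contains more than $P/(5r^3)$ consecutive elements, none of which is an $L$-structure.
\end{theorem}

Inequality \eqref{ineq} is the counterpart of Jabuka's genus bound. The second assertion does not involve the genus, and it combines with \eqref{seed} as follows.

\begin{corollary}\label{Lspace}
Let $K$ be a nontrivial knot, and let $r=p/q$ with $p$ divisible by a prime power $N\ge10|r|^3$. If $S^3_r(K)$ is $SU(2)$-abelian, then it is an instanton $L$-space, $K$ is fibered, and $2g(K)-1\le|r|$.

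For every $R$, the hypothesis on $p$ holds for all but finitely many slopes with $2<|r|\le R$.
\end{corollary}

Baldwin and Sivek \cite{BS1,BS2} proved these conclusions under the hypothesis $\ell=P$. That hypothesis holds for all knots only when $P$ is a prime power.

\begin{remark}
We do not determine $\cS$ exactly, and we do not know whether all its accumulation points are integers. We also leave open whether $SU(2)$-abelian surgeries are instanton $L$-spaces for the discrete set of slopes omitted from Corollary \ref{Lspace}.
\end{remark}

\subsection{Examples}

\begin{example}\label{torus}
Surgery of slope $ab\pm1/q$ on the torus knot $T_{(a,b)}$ gives a lens space \cite{Moser}. So every positive integer with at least two distinct prime factors is an accumulation point of $\cS$. For $R\ge 6$, the bound $C_R/q$ in Theorem \ref{main} cannot be replaced by $o(1/q)$.
\end{example}

\begin{example}\label{degenerate}
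Let $r=2\cdot6^k/q>2$ with $k\ge2$, and let $K$ be any knot with the Alexander polynomial of $T_{(2^k,3^k)}$. The proportion of $L$-structures tends to zero as $k$ grows, and inequality \eqref{ineq} gives no obstruction. Nevertheless, Corollary \ref{Lspace} applies once $3^k\ge10r^3$.
\end{example}

\subsection{Applications}
One can name intervals that miss $\cS$ without computing $A_R$.

\begin{proposition}\label{explicit}
Let $s>0$ be an irrational algebraic number, or a fraction in lowest terms whose numerator is a prime at least $7$. Then there is a $\delta>0$ such that $\pi_1(S^3_r(K))$ has an irreducible $SU(2)$ representation for every nontrivial knot $K$ and every slope $r$ with $0<|r-s|<\delta$.
\end{proposition}

For instance, $100+1/q$ lies in $\cS$ for every $q$, while $101+1/q$ does so for only finitely many $q$.

\subsection{Organization}
Section \ref{background} collects the results we use on representations and instanton homology. Theorem \ref{count}, Corollary \ref{Lspace} and Theorem \ref{main} are proved, in that order, in Section \ref{proofs}. Section \ref{examples} contains the computations for Example \ref{degenerate} and Proposition \ref{explicit}.

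\section{Background material}\label{background}

\subsection{Representations of knot groups}
Let $M$ be the exterior of $K$. Any representation $\rho:\pi_1(M)\to SU(2)$ can be conjugated so that
$$\rho(\mu)=\diag(e^{\pi \mathrm ix},e^{-\pi \mathrm ix}),\qquad \rho(\lambda)=\diag(e^{-2\pi \mathrm iy},e^{2\pi \mathrm iy}),$$
with $(x,y)\in[0,1]\times\R/\Z$. We call $(x,y)$ the \emph{coordinates} of $\rho$. Abelian representations have $y=0$. We call $x\in(0,1)$ a \emph{root}, and $(x,0)$ a \emph{root point}, if $\Delta_K(e^{2\pi \mathrm ix})=0$.

An abelian representation that is a limit of irreducible ones lies over a root point \cite{Klassen}. In particular, a central representation is never such a limit: the Zariski tangent space there has dimension three and is filled by abelian representations. Hence the set
$$\Gamma=\{\text{coordinates of irreducible representations}\}\cup\{\text{root points}\}$$
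is a compact subset of $(0,1)\times\R/\Z$.

For $i\in\Z$, define the \emph{spiral}
$$\gamma_i=\{(x,y)\mid y\equiv(Px-i)/Q \bmod 1\}.$$
It joins the two boundary circles of the cylinder. It crosses $y=0$ at the points $x=j/P$ with $j\equiv i\pmod Q$, always in the same direction.

\begin{lemma}\label{spiral}
If $S^3_r(K)$ is $SU(2)$-abelian, then no irreducible representation of $\pi_1(M)$ has coordinates on a spiral.
\end{lemma}

\begin{proof}
The eigenvalues of $\rho(\mu^p\lambda^q)$ are $e^{\pm\pi \mathrm i(px-2qy)}$. Suppose that $Px-Qy\in\Z$. If $p$ is even then $\rho(\mu^p\lambda^q)=1$. If $p$ is odd then $\rho(\mu^p\lambda^q)=\pm1$, and we can arrange the sign to be $+$ by multiplying $\rho$ by the character $\mu\mapsto-1$. In both cases we obtain a representation of $\pi_1(S^3_r(K))$, so $\rho$ is abelian.
\end{proof}

\subsection{Counting representations}
For $0<x<1$, let $\sigma(x)$ be the Tristram--Levine signature of $K$ at $e^{2\pi \mathrm ix}$. Set $\sigma(x)=0$ for all other real $x$. This function is locally constant away from the roots, jumps by $\pm2$ at a simple root, and satisfies $\sigma(1-x)=\sigma(x)$. It is nonzero at any $x\in(0,1)$ with $\Delta_K(e^{2\pi \mathrm ix})<0$.

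\begin{theorem}[Casson, Taubes \cite{Taubes}, Herald \cite{H1,H2}]\label{chain}
Every neighborhood of $\Gamma$ contains an integral $1$-chain $c$, with boundary supported on the root points, such that
$$c\cdot(\{x\}\times\R/\Z)=\tfrac12\sigma(x)\qquad\text{and}\qquad c\cdot\{y=\tfrac12\}=\pm\Delta_K''(1).$$
The first equation holds for all $x\in(0,1)$ that are not roots.
\end{theorem}

Here is how this form of the statement arises from the references. After a small generic holonomy perturbation, the irreducible flat connections on $M$ form an oriented $1$-manifold. Its finitely many ends converge to abelian connections near the root points. Take its image in the cylinder, and join the ends to the root points by short arcs. The first equation is the main theorem of \cite{H2}; see also \cite{HK}. For the second, slide the arc $y=\frac12$ to the arc $y=\frac x2$, which can be done without meeting a root point. The intersection number with the latter arc is, up to sign, twice the Casson invariant of $S^3_1(K)$.

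\subsection{Framed instanton homology}\label{framed}
All Floer groups have complex coefficients. Let $w$ be a curve in a rational homology sphere $Y$. Give $Y\#T^3$ the $U(2)$-bundle whose first Chern class is dual to $w$ together with a circle factor of $T^3$. We use the determinant-one gauge group, and normalize the Chern--Simons functional $\CS$ to take values in $\R/\Z$. The bundle on $T^3$ carries two flat connections. They are irreducible and nondegenerate, and their Chern--Simons invariants agree modulo $\frac12$.

The instanton homology $I(Y\#T^3)$ is relatively $\Z/8$-graded and consists of two copies of the framed group $I^\#(Y,w)$. It has an absolute $\Z/2$-grading for which
\begin{equation}\label{euler}
\chi\big(I(Y\#T^3)\big)=2\chi\big(I^\#(Y,w)\big)=2|H_1(Y;\Z)|
\end{equation}
\cite[Corollary 1.4]{Scaduto}.

\begin{theorem}\label{known}
Let $K$ be a nontrivial knot and let $s>0$ be rational.
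\begin{itemize}
\item[(i)] {\rm(Baldwin--Sivek \cite{BS3})} The dimension of $I^\#(S^3_s(K),w)$ does not depend on $w$.
\item[(ii)] {\rm(Baldwin--Sivek \cite{BS2})} If $S^3_s(K)$ is an instanton $L$-space, then $K$ is fibered, and its instanton $L$-space slopes are exactly the rational numbers in $[2g(K)-1,\infty)$.
\item[(iii)] {\rm(Li--Ye \cite{LY1})} In that case all coefficients of $\Delta_K$ lie in $\{0,\pm1\}$.
\end{itemize}
\end{theorem}

\subsection{Perturbations and spectral numbers}\label{perturb}
We use the standard theory of holonomy perturbations $\Phi$; see \cite[Section 5.5]{Donaldson} and \cite[Section 3]{KM2}. These are bounded, real-valued, gauge-invariant functions of the connection. The critical set of $\CS+\Phi$ is compact, and it varies upper semicontinuously with $\Phi$. Holonomy perturbations approximate any smooth function on a compact submanifold of irreducible connections.

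Suppose that all critical points of $\CS+\Phi$ on $Y\#T^3$ are irreducible. This is automatic when $\Phi$ is supported in $Y$. An arbitrarily small further perturbation then makes $\Phi$ \emph{regular}, in the sense that the Floer complex is defined. This complex computes $I(Y\#T^3)$ even if $\Phi$ is large, as in \cite{BD,KM1}.

For regular $\Phi$, pass to the infinite cyclic cover of the configuration space on which $\CS$ is real-valued. The Floer complex becomes $\Z$-graded and is finite-dimensional in each degree. Its differential decreases $\CS+\Phi$. For a nonzero homogeneous class $\xi$, let $c(\xi,\Phi)$ be the least $t$ such that $\xi$ is represented by a combination of critical points with $\CS+\Phi\le t$. This \emph{spectral number} is the value of $\CS+\Phi$ at a critical point of the same degree as $\xi$.

\begin{lemma}\label{hofer}
Let $\Phi$ and $\Phi'$ be regular, and let $\xi$ and $\xi'$ correspond under the continuation isomorphism. Then
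$$\inf(\Phi'-\Phi)\le c(\xi',\Phi')-c(\xi,\Phi)\le\sup(\Phi'-\Phi).$$
\end{lemma}

\begin{proof}
Use the path $\Phi_t=\Phi+\beta(t)(\Phi'-\Phi)$, where $\beta$ increases from $0$ to $1$. Along a solution of the continuation equation,
$$\tfrac d{dt}(\CS+\Phi_t)=-\|\operatorname{grad}(\CS+\Phi_t)\|^2+\beta'(t)(\Phi'-\Phi).$$
So the continuation map raises the filtration level by at most $\sup(\Phi'-\Phi)$. The auxiliary perturbation needed for transversality adds an error that can be made arbitrarily small. This proves the upper bound. The lower bound follows from the same argument for the inverse map.
\end{proof}

This estimate is the analogue of a familiar one in symplectic topology \cite{Schwarz}. For other uses of the Chern--Simons filtration, see \cite{Daemi,NST,DLM}.

\section{Proofs}\label{proofs}

\subsection{Proof of Theorem \ref{count}}
Let $K$ and $r$ be as in the theorem, so that $r>2$. Put
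$$m=\left\lfloor\frac{r+1}2\right\rfloor\ge1,\qquad Y=S^3_{2m}(K)=M\cup(S^1\times D^2).$$
Here the loops $S^1\times\{z\}$ are parallel to $\mu$, and $\partial D^2$ is $\mu^{2m}\lambda$. Let $w$ be one of these loops.

We claim that
\begin{equation}\label{odd}
I(Y\#T^3)\text{ contains a nonzero class of odd degree.}
\end{equation}
Otherwise $\dim I^\#(Y,w)=2m$ by \eqref{euler}, and $Y$ is an instanton $L$-space by Theorem \ref{known}(i). Part (ii) then gives $2g(K)-1\le2m$, and hence $2g(K)-1\le2m-1\le r$. So $S^3_r(K)$ is an instanton $L$-space, contrary to our assumption.

The rest of the proof has two steps.
\begin{itemize}
\item[(a)] We perturb $\CS$ so that its critical points lie along a spiral. An odd class cannot be carried by an $L$-structure. Following its spectral number from one spiral to the next gives a sequence of non-$L$-structures whose Chern--Simons values change slowly.
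\item[(b)] We show that such a sequence must advance by exactly $1$ at all but $O(r^2)$ of its steps.
\end{itemize}

Call a smooth function $h:[0,1]\to(0,m+1)$ a \emph{profile} if it equals $mx+\frac12$ near $0$ and $1$, and takes each value $k\in\{1,\dots,m\}$ at exactly one point $x_k$, where $h'(x_k)>0$. We call $x_k$ a \emph{crossing}. It is \emph{good} if it is not a root. Put
$$H(x)=\int_0^xh,\qquad G(x)=H(x)-\tfrac m2x^2-\tfrac12x.$$
Since $G$ is constant near $0$ and near $1$, it defines a smooth class function on $SU(2)$, with value $G(x)$ at $\diag(e^{\pi \mathrm ix},e^{-\pi \mathrm ix})$.

Regard connections on $Y$ as $SU(2)$ connections on the complement of $w$ with holonomy $-1$ around $w$. Fix a nonnegative $2$-form $\nu$ of integral one, supported in the interior of $D^2$ and away from $w$. Define
$$\Phi_h(A)=-\int_{D^2}G\big(\operatorname{Hol}_{S^1\times\{z\}}A\big)\,\nu(z).$$
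We use the description of the critical points in \cite{BD} and \cite[Section 2]{KM1}. With the appropriate sign convention for $\CS$, restriction to $M$ identifies the critical points of $\CS+\Phi_h$ on $Y$ with the conjugacy classes of representations of $\pi_1(M)$ satisfying
$$y\equiv mx+\tfrac12+G'(x)=h(x)\pmod 1.$$
(The opposite convention dualizes the Floer complex and does not affect \eqref{odd}.) In particular, the abelian critical points correspond to the crossings.

A critical point on $Y\#T^3$ is obtained by gluing a critical point on $Y$ to one of the two flat connections on $T^3$. The gluing parameter ranges over $S^2$ if the former is abelian, and over $SO(3)$ if it is irreducible. So each crossing gives two spheres of critical points.

\begin{lemma}\label{values}
There is a constant $c_0$, independent of $h$ and $k$, such that
$$\CS+\Phi_h\equiv c_0+kx_k-H(x_k)\pmod{\tfrac12\Z}$$
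on both spheres of the crossing $x_k$. If $x_k$ is good, both spheres are Morse--Bott nondegenerate.
\end{lemma}

\begin{proof}
For $0\le s\le1$, let $A_{s,k}$ be the diagonal connection on $Y$ with the following properties. It is flat on $M$ with coordinates $(s,0)$. It has holonomy angle $\pi s$ along each loop $S^1\times\{z\}$. Its curvature on $S^1\times D^2$ is
$$2\pi\big(k-ms-\tfrac12\big)\,\nu\,\diag(-\mathrm i,\mathrm i).$$
The critical point at the crossing is $A_{x_k,k}$. The variation formula $\delta\CS=\frac1{4\pi^2}\int\operatorname{tr}(\delta A\wedge F_A)$ gives
$$\frac d{ds}\CS(A_{s,k})=k-ms-\tfrac12 .$$
The connections $A_{0,k}$ are trivial on $M$ and are pulled back from $D^2$ on the solid torus. They can be joined to one another through connections of this kind, along which the variation vanishes. So $\CS(A_{0,k})$ does not depend on $k$. Now integrate from $0$ to $x_k$, and add $\Phi_h=-G(x_k)$ and the contribution of $T^3$. This gives the formula.

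Suppose that $x_k$ is good. The kernel of the Hessian on $Y$ is the first cohomology of the perturbed deformation complex. We compute it by Mayer--Vietoris for $M\cup(S^1\times D^2)$, as in \cite{H1}, splitting the coefficients as $\R\oplus\C$.

The real part is the intersection of the tangent lines to $y=k$ and $y=h(x)$. It vanishes because $h'(x_k)>0$. On the complex part, the holonomy along $S^1$ is $e^{2\pi \mathrm ix_k}\ne1$, so the boundary torus is acyclic. The solid torus contributes nothing either. Indeed, the $S^1$-component of a cocycle can be gauged away, and the cocycle is then parallel along $S^1$ and hence zero. What remains is the twisted group $H^1(M;\C)$, which vanishes because $x_k$ is not a root.

So the critical point on $Y$ is nondegenerate. The flat connections on $T^3$ are nondegenerate as well. By Mayer--Vietoris for the connected sum, the kernel on $Y\#T^3$ is the tangent space to the sphere of gluing parameters.
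\end{proof}

The \emph{parity} of a Morse--Bott critical manifold is the $\Z/2$-degree of the minimum of a small Morse function on it.

\begin{lemma}\label{parity}
The spheres of a good crossing have even parity.
\end{lemma}

\begin{proof}
Changing $h$ away from $x_k$ alters neither the spheres of $x_k$ nor their Hessians. So we may move the other crossings off the roots and assume that all $m$ crossings are good.

The abelian critical points on $Y$ are now nondegenerate and isolated. A small perturbation supported in $Y$ preserves them and their parities, and makes the irreducible critical points on $Y$ nondegenerate. The critical set on $Y\#T^3$ is then Morse--Bott. It consists of $2m$ spheres and finitely many copies of $SO(3)$. Each sphere contributes $\pm2$ to the Euler characteristic, according to its parity, and each $SO(3)$ contributes $0$. By \eqref{euler} the total is $4m$, so every sphere is even.
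\end{proof}

Let $J=\{i\in\Z\mid-Q/2\le i\le0\}$. This set has more than $Q/2$ elements, and they are distinct modulo $Q$. The next proposition completes step (a).

\begin{proposition}\label{walk}
For each $i\in J$ there is an integer $j_i\equiv i\pmod Q$, with $0<j_i<P$, that is not an $L$-structure. These integers can be chosen so that
\begin{equation}\label{step}
\frac{j_{i+1}^2-j_i^2}{2PQ}\in\Big[0,\frac1Q\Big]+\frac12\Z\qquad\text{whenever }i,i+1\in J .
\end{equation}
\end{proposition}

\begin{proof}
Take $0<\epsilon<1/P$ so small that $\Gamma\subset(\epsilon,1-\epsilon)\times\R/\Z$. Let $i\in J$. On $[\epsilon,1-\epsilon]$ we have
$$0<\frac{Px-i}Q<\frac{r+1}2<m+1,$$
and the values at the two endpoints are not integers. So this linear function extends to a profile $h_i$. Profiles are bounded by $m+1$, so uniformly in $x$,
\begin{equation}\label{H}
H_i(x)=\frac{Px^2}{2Q}-\frac{ix}Q+O(\epsilon).
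\end{equation}

By Lemma \ref{spiral} and the choice of $\epsilon$, no irreducible representation lies on the graph of $h_i$. Hence the critical set of $\CS+\Phi_{h_i}$ on $Y\#T^3$ consists of the spheres of the crossings. A crossing that is not good lies in $(\epsilon,1-\epsilon)$. It therefore has the form $x_k=j/P$, where $j=i+kQ$ is not an $L$-structure. By Lemma \ref{values} and \eqref{H}, its critical value modulo $\frac12\Z$ is
\begin{equation}\label{action}
c_0+\frac{(i+kQ)x_k}Q-\frac{Px_k^2}{2Q}+O(\epsilon)=c_0+\frac{j^2}{2PQ}+O(\epsilon).
\end{equation}

Choose a holonomy perturbation that restricts, on each sphere of a good crossing, to a Morse function with two critical points. Add a small multiple of it to $\Phi_{h_i}$, and then a much smaller term, to obtain a regular perturbation $\Phi_i$ with $|\Phi_i-\Phi_{h_i}|<\epsilon$. By Lemmas \ref{values} and \ref{parity}, the critical points near these spheres all have even degree. By compactness, if the added terms are small enough, every other critical value has the form \eqref{action} for a non-$L$-structure $j\equiv i\pmod Q$.

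Take a homogeneous class of odd degree, as provided by \eqref{odd}. Transport it from each $\Phi_i$ to the next by continuation, and let $c_i'$ be its spectral number for $\Phi_i$. This is the value at a critical point of odd degree, so it has the form \eqref{action} for some $j=j_i$.

By \eqref{H}, we have $H_i-H_{i+1}=x/Q+O(\epsilon)$. The function $\Phi_{h_{i+1}}-\Phi_{h_i}$ is an average of values of $H_i-H_{i+1}$. So Lemma \ref{hofer} gives
$$-O(\epsilon)\le c'_{i+1}-c'_i\le\frac1Q+O(\epsilon).$$
Thus \eqref{step} holds up to an error $O(\epsilon)$. There are only finitely many possible sequences $(j_i)$, so one of them occurs for arbitrarily small $\epsilon$. That sequence satisfies \eqref{step} exactly.
\end{proof}

The $j_i$ are distinct, so $P-\ell\ge|J|>Q/2$. This proves \eqref{ineq}. Since
$$\frac P{5r^3}=\frac Q{10r^2},$$
the second assertion of the theorem is already proved if $Q\le2$. For larger $Q$ we need step (b).

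\begin{lemma}\label{jumps}
If $Q\ge3$, then $j_{i+1}\ne j_i+1$ for at most $r(4r+1)$ values of $i$.
\end{lemma}

\begin{proof}
At such a step, write $j=j_i$ and $d=j_{i+1}-j_i=1+eQ$, where $e\ne0$ is an integer. Since $|d|<P$, we have $|e|\le P/Q=r/2$. So there are at most $r$ choices of $e$. Fix one, and note that $|d|\ge|e|Q/2$.

The left side of \eqref{step} equals
$$\frac dQ\cdot\frac{2j+d}{2P},$$
which lies strictly between $0$ and $d/Q=e+1/Q$. At most $2|e|+1$ of the intervals $[\frac n2,\frac n2+\frac1Q]$, $n\in\Z$, meet this range. Each of them confines $j$ to an interval of length $P/|d|\le r/|e|$. So the number of possible values of $j$ is at most
$$(2|e|+1)\Big(\frac r{|e|}+1\Big)\le3r+2|e|+1\le4r+1 .$$
Distinct values of $i$ have distinct values of $j_i$, and the lemma follows.
\end{proof}

Since $r>2$, the set $J$ is a union of at most $4r^2+r+1\le5r^2$ intervals on which $j_i-i$ is constant. One of them has more than $Q/(10r^2)$ elements. The corresponding $j_i$ are consecutive, and none is an $L$-structure. This completes the proof of Theorem \ref{count}. \qed

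\subsection{Proof of Corollary \ref{Lspace}}
After mirroring, we have $r>2$. One of $N$ and $N/2$ is a prime power $N'\ge5r^3$ dividing $P$. By \eqref{seed}, every multiple of $P/N'$ is an $L$-structure. Any set of more than $P/(5r^3)$ consecutive integers contains such a multiple. So $S^3_r(K)$ is an instanton $L$-space by Theorem \ref{count}. Theorem \ref{known}(ii) gives the other conclusions.

Only finitely many positive integers $p$ have all their prime power divisors below $10R^3$. Each of them is the numerator of finitely many slopes greater than $2$. This proves the last assertion. \qed

\subsection{Proof of Theorem \ref{main}}
Suppose that $S^3_r(K)$ is $SU(2)$-abelian, with $r>2$. Call an integer $i$ \emph{clean} if every $j\equiv i\pmod Q$ with $0<j<P$ is an $L$-structure. Put
$$F(i)=\sum_{k\in\Z}\sigma\Big(\frac{i+kQ}P\Big).$$

\begin{lemma}\label{identity}
The function $F$ takes the same value at all clean integers, and this value is $\pm2\Delta_K''(1)$.
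\end{lemma}

\begin{proof}
There are only finitely many spirals, and by Lemma \ref{spiral} the clean ones miss $\Gamma$. So the chain $c$ of Theorem \ref{chain} can be chosen disjoint from them.

Let $c'$ be the $1$-chain along $y=0$ that has the same intersection numbers with the vertical circles as $c$. Its multiplicity at $x$ is $\frac12\sigma(x)$, up to an overall sign. These intersection numbers determine the boundary of each chain, so $c-c'$ is a cycle in the open cylinder. Such a cycle has the same intersection number with every arc running from $x=0$ to $x=1$. For the arc $y=\frac12$ this number is $\pm\Delta_K''(1)$. For a clean spiral $\gamma_i$ it is $\pm\frac12F(i)$, with a sign that does not depend on $i$.
\end{proof}

\begin{lemma}\label{pair}
If $\sigma$ is nonzero at some point that is not a root, then there are roots $x\ne x'$ and an integer $n$ with
\begin{equation}\label{near}
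\Big|\frac r2(x'-x)-n\Big|\le\frac1Q .
\end{equation}
\end{lemma}

\begin{proof}
Since $\sigma$ vanishes near $0$, it has a nonzero jump at some root $x$. As $\Delta_K(-1)$ is odd, $1-x$ is a different root. This settles the case $Q=1$.

Let $Q\ge2$, and let $i_-<Px<i_+$ be the nearest integers strictly below and above $Px$. Suppose that no root $x'\ne x$ has $Px'\in[i_-,i_+]+Q\Z$. Then $i_-$ and $i_+$ are clean, and $F(i_+)-F(i_-)$ is the jump of $\sigma$ at $x$. This contradicts Lemma \ref{identity}. So some root $x'\neq x$ satisfies $|P(x'-x)-nQ|\le1$ for an integer $n$.
\end{proof}

Now fix $R>2$. Let $\mathcal P_R$ be the finite set of polynomials
$$\Delta(t)=a_0+\sum_{k=1}^ga_k(t^k+t^{-k})$$
with $1\le g\le(R+1)/2$, all $a_k\in\{0,\pm1\}$, $a_g\ne0$ and $\Delta(1)=1$.

Each of them is negative somewhere on the unit circle, by an averaging argument of the kind used in \cite{KoM}. Choose $\theta$ with $a_g\cos(g\theta)=-1$. The average of $\Delta$ over the $g$ points $e^{\mathrm i(\theta+2\pi k/g)}$ is then $a_0-2<0$.

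Let $A_R$ consist of the following numbers and their negatives:
\begin{itemize}
\item the finitely many slopes in $(2,R]$ that fail the hypothesis of Corollary \ref{Lspace};
\item the numbers $2n/(x'-x)$, where $n\in\Z$ has $|n|\le R/2+1$, and $x\ne x'$ are points of $(0,1)$ for which $e^{2\pi \mathrm ix}$ and $e^{2\pi \mathrm ix'}$ are zeros of the same polynomial in $\mathcal P_R$.
\end{itemize}
Let $C_R$ be the largest value of $2/|x'-x|$ among these pairs.

Suppose that $K$ is nontrivial and that $S^3_r(K)$ is $SU(2)$-abelian, with $r=p/q\in(2,R]$ and $r\notin A_R$. By Corollary \ref{Lspace}, the surgery is an instanton $L$-space and $K$ is fibered of genus at most $(R+1)/2$. By Theorem \ref{known}(iii), we have $\Delta_K\in\mathcal P_R$. So $\Delta_K$ is negative somewhere on the unit circle, and Lemma \ref{pair} applies. Since $Q\ge q$, inequality \eqref{near} gives $|n|\le R/2+1$ and
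$$\Big|r-\frac{2n}{x'-x}\Big|\le\frac{C_R}q .$$
Negative slopes follow by mirroring, and slopes in $[-2,2]$ are covered by \cite{KM1}. \qed

\section{Examples}\label{examples}

\subsection{Computations for Example \ref{degenerate}}
Here $P=6^k$ and $Q=q<P$. The zeros of $\Delta_K$ are the $P$-th roots of unity that are neither $2^k$-th nor $3^k$-th roots of unity. So $\ell=2^k+3^k-1$, and the only $L$-structures are those given by \eqref{seed}. For $k\ge2$,
$$P-\ell=(2^k-1)(3^k-1)>P/2>Q/2,$$
so \eqref{ineq} holds. On the other hand, $N=3^k$ is a prime power dividing $p$.

\subsection{Computations for Proposition \ref{explicit}}
Suppose that $s>0$ is a limit of distinct slopes $r=p/q$ in $\cS$. Then $s\ge2$ and $q\to\infty$. By the proof of Theorem \ref{main}, we may pass to a subsequence along which Corollary \ref{Lspace} applies, the knots share one Alexander polynomial $\Delta$, and \eqref{near} holds with fixed $x$, $x'$ and $n$. The polynomial $\Delta$ has coefficients in $\{0,\pm1\}$ and has $2g$ zeros, counted with multiplicity, where $2g\le s+1$. In the limit, $x'-x=2n/s$. So $\Delta$ has distinct zeros $z,z'$ on the unit circle with
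\begin{equation}\label{ratio}
z'/z=e^{4\pi \mathrm in/s},\qquad n\ne0 .
\end{equation}
The left side is algebraic. By the Gelfond--Schneider theorem, $s$ is not an irrational algebraic number.

Now let $s=a/b$, with $a\ge7$ prime. We first determine $\Delta$. Let $U$ be the group of $a$-th roots of unity, and let $Z$ be the set of zeros of $\Delta$ in the coset $zU$. By \eqref{ratio}, we have $|Z|\ge2$.

We also have $|Z|<a$. Otherwise $zU$ consists of zeros. It is then not closed under complex conjugation, since $\pm1$ are not zeros. This would give $2a>a+1$ zeros.

As $|Z|$ is invertible modulo $a$, there is a unique $v\in zU$ with
$$v^{|Z|}=\prod_{u\in Z}u .$$
Choose $u\in Z$ with $u\ne v$. A Galois automorphism fixing $u$ preserves $zU$ and $Z$, and so it fixes $v$. Hence $\mathbb Q(u)$ contains the primitive $a$-th root of unity $u/v$. It follows that $a-1$ divides the degree of $u$, which is at most $a/b+1$. Therefore $b=1$ and $\mathbb Q(u)=\mathbb Q(U)$.

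Thus $u$ is an algebraic integer of modulus one in an abelian field, so all its conjugates have modulus one. By Kronecker's theorem it is a root of unity. Its order divides $2a$ and is not a prime power, so it equals $2a$.

Consequently $\Delta$ is the Alexander polynomial of $T_{(2,a)}$ multiplied by one of
$$1,\qquad t-1+t^{-1},\qquad -t+3-t^{-1}.$$
The last two products have second coefficient $-2$ and $4$ respectively, which is not allowed. So $\Delta$ is the Alexander polynomial of $T_{(2,a)}$, and $\Delta''(1)=(a^2-1)/4$.

Far along the sequence we have $Q>2g$, so some integer $i$ is clean. By Lemma \ref{identity},
$$|F(i)|=\frac{a^2-1}2 .$$
On the other hand, the roots are simple and occur at odd multiples of $1/(2a)$. So
$$|\sigma(x)|\le2a\min(x,1-x)+1\qquad\text{for }0<x<1\text{ not a root.}$$
The sum $F(i)$ runs over at most $r/2+1$ points of $(0,1)$, spaced $2/r$ apart. The function $\min(x,1-x)$ is unimodal, with integral $\frac14$ and maximum $\frac12$. Its sum over these points is therefore at most $r/8+\frac12$. Letting $r\to a$, we obtain
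$$\frac{a^2-1}2\le\frac{a^2}4+\frac{3a}2+1 .$$
This fails for $a\ge7$. So $s$ is not an accumulation point of $\cS$, which proves Proposition \ref{explicit}. \qed

\end{document}
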